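\documentclass[a4paper,11pt]{article}
\usepackage[textheight=236mm,textwidth=156mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{bbm}
\usepackage{cite}
\usepackage{microtype}
\usepackage[colorlinks=false]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\allone}{\mathbbm{1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\rk}{rk}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\Rank}{\textup{\textsc{Chv\'atal Rank}}}
\newcommand{\isclaim}{\renewcommand{\qedsymbol}{$\lozenge$}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}

\begin{document}

\title{On the Complexity of Computing the Chv\'atal Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Chv\'atal rank of a rational polytope is the number of rounds of Gomory-Chv\'atal cuts needed to reach its integer hull.
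We prove that computing it is EXPTIME-hard, so that no polynomial-time algorithm exists, whether or not P equals NP.
For polytopes in the 0/1 cube, deciding whether the rank is at most a given number is strongly PSPACE-complete.
The problem is also PSPACE-hard in every sufficiently large fixed dimension, where integer programming itself is solvable in polynomial time.
\end{abstract}


\section{Introduction}

Consider a rational polytope $P \subseteq \R^n$ and its integer hull $P_I = \conv(P \cap \Z^n)$.
If $c \in \Z^n$ and $\delta \in \Z$ are such that $c^\top x < \delta+1$ for all $x \in P$, then $c^\top x \le \delta$ is a
\emph{Gomory-Chv\'atal cut} for $P$ \cite{Gom,Chv}, or a \emph{cut} for short.
The points that satisfy all cuts form the \emph{Gomory-Chv\'atal closure} $P'$, a rational polytope with $P_I \subseteq P' \subseteq P$.
Put $P^{(0)} = P$ and $P^{(k+1)} = (P^{(k)})'$.
Chv\'atal \cite{Chv} proved in 1973 that this sequence reaches $P_I$. The \emph{Chv\'atal rank} of $P$ is
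\[
  \rk(P) := \min \{ k \colon P^{(k)} = P_I \}.
\]

The rank is a standard measure of the strength of a linear relaxation, and much is known about how large it can be.
Already for triangles in the plane, it can be exponential in the encoding length (see \cite[Section 23.3]{Sch}).
For polytopes in $[0,1]^n$ it is bounded by a polynomial in $n$ \cite{BEHS,ES}.
Del Pia \cite{DP1} recently improved this bound to $O(n^2)$, which matches the examples of Rothvo\ss{} and Sanit\`a \cite{RS}.

Much less is known about determining the rank of a given polytope. We call the following decision problem \Rank. All numbers are encoded in binary.
\begin{quote}
  Given $k \in \N$, $A \in \Z^{m \times n}$ and $b \in \Z^m$ such that $P := \{ x \in \R^n \colon Ax \le b \}$ is bounded,
  decide whether $\rk(P) \le k$.
\end{quote}
The known hardness results involve at most one round of cuts.
Papadimitriou and Yannakakis \cite{PY} show that recognizing rank zero is coNP-complete.
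Eisenbrand \cite{Eis} shows the same for membership in $P'$.
Cornu\'ejols and Li \cite{CL} prove that deciding $\rk(P) \le 1$ is weakly NP-hard, and Cornu\'ejols, Lee and Li \cite{CLL} extend this to the 0/1 cube.
Brugger and Schulz \cite{BS} prove strong NP-hardness of the corresponding question for the $\{0,\frac12\}$-closure.
Under the promise that $\rk(P) \le 1$, integer feasibility is as hard as certain lattice problems \cite{DP2}.
In fixed dimension the known results are positive. Integer programs can be solved in polynomial time \cite{Len}, and
Bockmayr and Eisenbrand \cite{BE} construct $P'$ in polynomial time. Hence \Rank{} is in P when both $n$ and $k$ are fixed.

This leaves two questions. How hard is it to compute the Chv\'atal rank, in general and in the 0/1 cube?
And does the problem become tractable when only the dimension is fixed?
To our knowledge, no lower bound beyond NP- and coNP-hardness was known for the first question, and none at all for the second.
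Our main results are the following three theorems.

\begin{theorem} \label{thm:exp}
\Rank{} is EXPTIME-hard, even when $P_I$ is a box that is given with the input and $\rk(P) \le k+1$.
\end{theorem}

\begin{theorem} \label{thm:cube}
For polytopes $P \subseteq [0,1]^n$, \Rank{} is PSPACE-complete, even when all entries of $A$ and $b$ are bounded by a polynomial in $n$
and the inequalities $0 \le x \le \allone$ are part of the system.
\end{theorem}

\begin{theorem} \label{thm:fixed}
There is a constant $n_0$ such that \Rank{} is PSPACE-hard in every fixed dimension $n \ge n_0$.
\end{theorem}

Our starting point is the idea behind the reduction of Brugger and Schulz \cite{BS}.
Their polytopes have a known, simple integer hull, and one inequality is all that is missing from its description.
The multipliers that derive this inequality encode a solution of a combinatorial problem.
If there is no solution, an explicit fractional point survives all cuts.
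We carry this idea from one round to exponentially many.
The missing inequality is now always derived in the end, and the question is whether it can be derived one round early.
To measure time, we use the classical triangle of large rank \cite[Section 23.3]{Sch}.
Relative to its receding apex, most cuts make no progress, and the remaining ones can be made to simulate a computation.
We show that points survive by a protection argument in the style of \cite{CCH,BGHMP}.
Related results in proof complexity are the PSPACE-completeness of resolution depth \cite{Cha} and the EXPTIME-completeness of resolution width \cite{Ber}; we do not use them.

Section~\ref{sec:basic} describes the construction that is common to all three reductions.
The theorems are proved in Sections~\ref{sec:exp}--\ref{sec:fixed}.
In Section~\ref{sec:further} we draw consequences for the rank of a single inequality and for the affine hull of $P^{(k)}$.


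\section{The basic construction} \label{sec:basic}

We use variables $(u,x) \in [0,1] \times \R^n$ and write $t$ for the first coordinate of $x$.
Let $\tau(u) := \min\{u,1-u\}$. For an affine function $g$ and $N \ge 0$, the condition $g(x) \le N\tau(u)$ is a pair of linear inequalities.

\begin{lemma} \label{lem:round}
Let $Q \subseteq [0,1] \times \R^n$ be a rational polytope, $g$ an affine function with integer coefficients, and $N \ge 0$ an integer.
If $g(x) < N\tau(u)+1$ on $Q$, then $g(x) \le N\tau(u)$ on $Q'$.
In particular, this applies if $g(x) \le \beta\tau(u)$ on $Q$ for some real $\beta < N+2$.
\end{lemma}
\begin{proof}
Both $g(x) \le Nu$ and $g(x) \le N(1-u)$ are cuts. The last assertion follows from $0 \le \tau \le \frac12$.
\end{proof}

Each reduction will specify the following data:
\begin{itemize}
\item an integral system $Ax \le b$ and a vector $v \in \frac12\Z^n$ with $v_1 = 1$ and $\allone \le Av \le \frac32 \allone$;
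\item an even integer $B > \|b\|_\infty$, and $T := 4B$;
\item a rational polytope $C \subseteq \R^n$ such that $\Pi := \{ x \in C \colon t \le 0,\ Ax \le B\,Av \}$ is nonempty and integral.
\end{itemize}
From these data we build the polytope
\begin{equation} \label{eq:P}
  P := \bigl\{ (u,x) \in [0,1] \times C \colon\ t \le T\tau(u),\ \ A(x-Bv) \le (b+2B\,Av)\,\tau(u) \bigr\}.
\end{equation}
Since $\tau(0)=\tau(1)=0$, we have $P_I = [0,1] \times \Pi$.

We observe the slice $u=\frac12$ in coordinates that move by $v$ in every round. For $p \in \R^n$, let
\[
  p^{[k]} := p+(T-k)v
  \qquad\text{and}\qquad
  X_k := \bigl\{ p \in \R^n \colon \bigl(\tfrac12,\tfrac12 p^{[k]}\bigr) \in P^{(k)} \bigr\}.
\]
Thus $X_0$ consists of all $p$ with $Ap \le b$, $p_1 \le 0$ and $\frac12 p^{[0]} \in C$.
We call $c^\top v$ the \emph{speed} of an inequality $c^\top x \le \beta$. We say that this inequality \emph{holds in round $k$} if
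\[
  c^\top (x-Bv) \le \bigl(\beta+(2B-k)\,c^\top v\bigr)\,\tau(u) \qquad \text{for all } (u,x) \in P^{(k)}.
\]
For $u=\frac12$, this says that the inequality is valid for $X_k$.
The inequalities that hold in round $k$ are closed under nonnegative linear combinations, and all rows of $Ax \le b$ hold in round $0$.

The next two lemmas serve to bound the rank from above and from below.

\begin{lemma} \label{lem:upper}
\textup{(i)} Let $k<B$, let $c \in \Z^n$ with $c^\top v \ge 1$, and let $\beta' \ge -B$ with $\beta'-(k+1)c^\top v \in \Z$.
If $c^\top x \le \beta$ holds in round $k$ for some $\beta < \beta'+2-c^\top v$, then $c^\top x \le \beta'$ holds in round $k+1$.
In particular, the rows of $Ax \le b$ of speed $1$ hold in all rounds $k \le B$.

\textup{(ii)} We have $\rk(P) \le T$. If $t \le -1$ holds in some round $k \le B$, then $\rk(P) \le T-1$.
\end{lemma}
\begin{proof}
For (i), apply Lemma~\ref{lem:round} with $g(x) = c^\top(x-Bv)$ and $N = \beta'+(2B-k-1)c^\top v$.

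For (ii), note that the entries of $b+2B\,Av$ are integers between $0$ and $T-1$.
By Lemma~\ref{lem:round}, every round lowers each coefficient of $\tau(u)$ in \eqref{eq:P} by one until it is zero.
Hence $Ax \le B\,Av$ on $P^{(T-1)}$, and $t \le (T-k)\tau(u)$ on $P^{(k)}$ for $k \le T$. This gives $P^{(T)} = P_I$.

If $t \le -1$ holds in round $k \le B$, then $t < (T-k-2)\tau(u)+1$ on $P^{(k)}$.
Indeed, for $u \ne \frac12$ this follows from $t \le (T-k)\tau(u)$, and for $u=\frac12$ the hypothesis gives $t \le \frac12(T-k-1)$.
By Lemma~\ref{lem:round}, we obtain $t \le (T-k-2)\tau(u)$ on $P^{(k+1)}$, and then $t \le 0$ on $P^{(T-1)}$.
\end{proof}

\begin{lemma} \label{lem:lower}
A point $p$ belongs to $X_{k+1}$ if, for every nonzero $c \in \Z^n$, one of the following is true:
\begin{enumerate}
\item[\textup{(a)}] $c^\top p^{[k+1]} \le c^\top x$ for some $x \in 2\Pi$;
\item[\textup{(b)}] $c^\top q^{[k]} \ge \lceil c^\top p^{[k+1]} \rceil + 1$ for some $q \in X_k$.
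\end{enumerate}
Moreover, if $X_{T-1}$ contains a point with first coordinate $0$, then $\rk(P) = T$.
\end{lemma}
\begin{proof}
Note that (a) is true for $c=0$.
Let $\gamma u + c^\top x \le \delta$ be a cut for $P^{(k)}$. We must show that $\gamma + c^\top p^{[k+1]} \le 2\delta$.
In case (a), this holds because the cut is valid for $\{\frac12\} \times \Pi \subseteq P_I$.
In case (b), we have $\gamma + \lceil c^\top p^{[k+1]} \rceil + 1 \le \gamma + c^\top q^{[k]} < 2\delta+2$, and the left-hand side is an integer.
Finally, a point of $X_{T-1}$ with first coordinate $0$ corresponds to a point of $P^{(T-1)}$ with $t=\frac12$, which is not in $P_I$.
\end{proof}


\section{Proof of Theorem 1} \label{sec:exp}

We reduce from the following problem, a variant of the formula games of Stockmeyer and Chandra \cite{SC}.
For $a \in \{0,1\}^d$, let $a^i$ be obtained from $a$ by flipping bit $i$.
A \emph{rule} $r$ consists of a subcube $F_r = F_{r,1} \times \dots \times F_{r,d}$, where $\emptyset \ne F_{r,i} \subseteq \{0,1\}$,
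and a set $I_r$ of at most two coordinates that are fixed on $F_r$.
Given a list of rules, define $M_0 := \emptyset$ and
\[
  M_{k+1} := \{ a \colon \text{there is a rule $r$ with $a \in F_r$ and $a^i \in M_k$ for all $i \in I_r$} \}.
\]
These sets increase with $k$. A vector is \emph{marked} if it lies in one of them. The problem \textsc{Marking} is:
\begin{quote}
  Given $d \ge 4$, a list of rules, and $K \in \N$ such that $0$ is either in $M_K$ or unmarked, decide whether $0$ is marked.
\end{quote}

\begin{lemma} \label{lem:marking}
\textup{\textsc{Marking}} is EXPTIME-hard. It is PSPACE-hard if $K$ is given in unary.
\end{lemma}
\begin{proof}
Alternating polynomial space equals EXPTIME, and alternating polynomial time equals PSPACE \cite{CKS}.
Consider an alternating machine with one binary tape of polynomial length and at most two transitions for each state and scanned symbol.
We regard accepting states as universal, and rejecting states as existential, states without transitions.
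Encode a configuration by its tape and by one indicator bit for each pair of a state and a head position.
A \emph{move} is a transition together with a head position. It writes prescribed values to at most three bits.
Add one flag bit for each move; all flags are zero in a configuration.

For each state, head position and scanned symbol, take the subcube on which all flags are zero, the indicator bit is one, and the scanned bit has the given value.
If the state is existential, create one rule on this subcube for each applicable move, with $I_r$ consisting of its flag.
If it is universal, create a single rule, with $I_r$ consisting of the flags of all applicable moves.
Next, for each move and each pattern of the bits it writes, take the subcube with this pattern on which only the flag of the move is set.
Create a rule with $I_r$ consisting of the first bit that does not yet have its new value, or of the flag if there is no such bit.

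Then a configuration is marked if and only if it has an accepting computation tree. If the tree has depth $\ell$, the configuration lies in $M_{5\ell+1}$.
Complement coordinates so that the initial configuration becomes $0$.
We can always take $K=2^d$, and we can take $K$ polynomial if the machine runs in polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Consider an instance of \textsc{Marking}. We use variables $x=(t,y,z)$, where $y \in \R^d$ and $z$ has an entry $z_{r,i}$ for each rule $r$ and $i \in [d]$.
We put $z_{r,d+1} := z_{r,1}$. Define
\[
  f_a(x) := t + a^\top y \quad (a \in \{0,1\}^d), \qquad
  \pi_r(y) := 1 + 2\sum_{i \in I_r} \bigl( (2a_i-1)y_i - 1 \bigr) \quad (a \in F_r).
\]
The function $\pi_r$ does not depend on the choice of $a \in F_r$. Note that $(2a_i-1)y_i = f_a - f_{a^i}$.
For each rule $r$ and each $i \in [d]$, the system $Ax \le b$ contains the \emph{block} of one or two inequalities
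\begin{equation} \label{eq:block}
  t + d\sigma y_i + [i=1]\,\pi_r(y) + z_{r,i} - z_{r,i+1} \le 0 \qquad (\sigma \in F_{r,i}),
\end{equation}
where $[i=1]$ is $1$ if $i=1$ and $0$ otherwise.

Let $v$ be the first unit vector, so that $Av = \allone$.
Let $\rho := \kappa d^3$ for a sufficiently large absolute constant $\kappa \in \N$.
Let $B$ be the least even integer that exceeds $K$, $\|b\|_\infty$, and $\rho$ times the largest $\ell_1$-norm of a row of $A$.
With $C := [0,T] \times [-\rho,\rho]^{n-1}$ we get $\Pi = \{0\} \times [-\rho,\rho]^{n-1}$.
The polytope $P$ in \eqref{eq:P} can be constructed in polynomial time, $P_I$ is a box, and $\rk(P) \le T$.

\begin{claim} \label{claim:yes}
If $0$ is marked, then $\rk(P) \le T-1$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:yes}] \isclaim
We show by induction on $k \le K$ that $f_a \le -1$ holds in round $k$ for all $a \in M_k$.
Suppose that $a \in M_{k+1}$ because of rule $r$.
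Summing \eqref{eq:block} over $i$ with $\sigma = a_i$ shows that $d f_a + \pi_r \le 0$ holds in round $k$.
Adding $2(f_{a^i}+1) \le 0$ for all $i \in I_r$ gives $(d+2|I_r|) f_a \le -1$.
By Lemma~\ref{lem:upper}(i), $f_a \le -1$ holds in round $k+1$.
Since $f_0 = t$, the claim follows from Lemma~\ref{lem:upper}(ii).
\end{proof}

For the converse we will choose $z$ by \emph{balancing}. If $\alpha_1+\dots+\alpha_d \le 0$, then the numbers $z_i := \sum_{j<i} \alpha_j$, $i \in [d]$,
satisfy $\alpha_i + z_i - z_{i+1} \le 0$ for all $i \in [d]$, where $z_{d+1} := z_1$. They are integers if the $\alpha_i$ are.

\begin{claim} \label{claim:witness}
For every unmarked $a$ there is a solution $p_a$ of $Ax \le b$, $t \le 0$ with entries of size $O(d^2)$ and all $|y_i| \in \{\frac12,1\}$, such that
$f_a(p_a)=0$, $f_{a'}(p_a) \le 0$ for all $a'$, and $f_{a'}(p_a) \le -1$ for all marked $a'$.
\end{claim}
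\begin{proof}[Proof of Claim~\ref{claim:witness}] \isclaim
Define $y$ by letting $(2a_i-1)y_i$ be $1$ if $a^i$ is marked and $\frac12$ otherwise. Put $t := -a^\top y$.
Then $-f_{a'}$ is the sum of the $|y_i|$ over the coordinates in which $a'$ and $a$ differ. This gives the assertions on $f_{a'}$ and on $t=f_0$.

Let $r$ be a rule. By balancing, suitable values $z_{r,i}$ of size $O(d^2)$ exist if $d \max_{a' \in F_r} f_{a'} + \pi_r(y) \le 0$.
We always have $\pi_r(y) \le 1$. If $a \notin F_r$, the maximum is at most $-\frac12$, which suffices.
If $a \in F_r$, then $a^i$ is unmarked for some $i \in I_r$, and so $\pi_r(y) \le 0$.
\end{proof}

Let $S \subseteq [-\rho,\rho]^n$ consist of the points $p_a$ and of all integral solutions of $Ax \le b$, $t \le 0$ in $[-\rho,\rho]^n$.

\begin{claim} \label{claim:integer}
For every $c \in \Z^n$ with $c_1=1$, the maximum of $c^\top x$ over $S$ is an integer.
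\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:integer}] \isclaim
Write $c=(1,a,\gamma)$. Suppose first that $\gamma=0$ and $a \in \{0,1\}^d$, so that $c^\top x = f_a(x)$.
If $a$ is unmarked, all points $p_{a'}$ have value at most $0$, and $p_a$ has value $0$.
If $a$ is marked, they have value at most $-1$, and $(-1,0,0) \in S$ has value $-1$. All other points of $S$ are integral, so the claim holds.

In the remaining cases we show that for each $p=p_{a'}$ some integral point of $S$ has at least the same value.
We first find an integral direction $g$ with entries of size $O(d)$ such that $c^\top g \ge 0$, $g_1 \le -1$ and $Ag \le 0$,
and such that all entries of $Ag$ outside one \emph{exceptional} block are at most $-1$. Coordinates not mentioned are left unchanged.
\begin{itemize}
\item If some $\gamma_{r,i} \ne 0$, change $t$ by $-1$ and $z_{r,i}$ by the sign of $\gamma_{r,i}$.
The exceptional block is the one in which $z_{r,i}$ appears with this sign.
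\item If $\gamma=0$ and some $a_i \ge 2$, change $t$ by $-4$ and $y_i$ by $2$.
The left-hand sides in block $(r,j)$ grow by at most $-4+2d[j=i]+4[j=1]$.
\item If $\gamma=0$ and some $a_i \le -1$, change both $t$ and $y_i$ by $-2$.
The left-hand sides in block $(r,j)$ grow by at most $-2+4[j=1]$.
\end{itemize}
In the last two cases the bounds sum over $j$ to $4-2d \le -d$.
Balancing therefore yields a change of $z$ for which $Ag \le -\allone$, and any block may be called exceptional.

Let $h(x) \le 0$ be the inequality of the exceptional block whose left-hand side is largest at $p$.
The function $c^\top x-h(x)$ does not depend on $t$.
Round each $y$- and $z$-coordinate of $p$ up or down so that this function does not decrease, and then choose $t$ so that $h$ vanishes.
The resulting point $\bar p$ is integral, and $c^\top \bar p \ge c^\top p - h(p) \ge c^\top p$.
The $y_i$ are nonzero at $p$ and rounding does not reverse their signs, so $\bar p$ satisfies the whole exceptional block.
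It has entries of size $O(d^2)$, and it violates the other blocks and $t \le 0$ by at most $O(d^2)$.
Hence $\bar p + \lambda g \in S$ for some positive integer $\lambda = O(d^2)$, provided that $\kappa$ is large enough.
\end{proof}

\begin{claim} \label{claim:survive}
If $p \in S$ and $p^{[k]}_1 \ge 0$, then $p \in X_k$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:survive}] \isclaim
This is clear for $k=0$. Let $p^{[k+1]}_1 \ge 0$ and $c \in \Z^n$. We verify the condition of Lemma~\ref{lem:lower}.
For $q \in S$, let $\hat q \in 2\Pi$ be obtained from $q$ by setting its first coordinate to zero.
If $c_1 \le 0$, then (a) holds with $x=\hat p$. If $c_1 \ge 2$, then (b) holds with $q=p$.
If $c_1=1$, let $q$ maximize $c^\top x$ over $S$. By Claim~\ref{claim:integer},
\[
  c^\top q^{[k]} \ge \lceil c^\top p \rceil + T-k = \lceil c^\top p^{[k+1]} \rceil + 1.
\]
If $q^{[k]}_1 \ge 0$, then $q \in X_k$ by induction and (b) holds. Otherwise $c^\top \hat q \ge c^\top q^{[k]}$ and (a) holds.
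\end{proof}

If $0$ is unmarked, then the point $p_0$ has first coordinate $0$ and lies in $X_{T-1}$, so $\rk(P)=T$ by Lemma~\ref{lem:lower}.
Together with Claim~\ref{claim:yes}, this shows that $\rk(P) \le T-1$ if and only if $0$ is marked.
\end{proof}


\section{Proof of Theorem 2} \label{sec:cube}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
We begin with an upper bound that applies to all polytopes.

\begin{claim} \label{claim:space}
Whether a given inequality is valid for $P^{(k)}$, and whether $\rk(P) \le k$, can be decided in space polynomial in $k$ and the input length.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:space}] \isclaim
The closure of a polytope $\{x \in \R^n \colon Ax \le b\}$ with integral data is described by $Ax \le b$ and the cuts $\lambda^\top Ax \le \lfloor \lambda^\top b \rfloor$,
where $\lambda^\top A$ is integral and $\lambda \in [0,1)^m$ has at most $n$ nonzero entries.
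(Take a basic optimal dual solution and remove its integer part; see \cite[Section 5.2]{CCZ}.)
Let $\Sigma_0$ be the input system and $\Delta$ its largest absolute entry.
By induction, $P^{(j)}$ is described by the set $\Sigma_j$ of all cuts for $P^{(j-1)}$ whose entries have absolute value at most $n^j\Delta$.

By Helly's theorem, a weak or strict inequality is valid for $P^{(j)}$ if and only if it is implied by at most $n+1$ members of $\Sigma_j$.
We enumerate all candidates for these members. Membership in $\Sigma_j$ is the validity of a strict inequality for $P^{(j-1)}$, which we test recursively.
The recursion has depth $k$, and each level needs polynomial space.
Finally, $\rk(P) > k$ if and only if $P^{(k)}$ has a fractional vertex.
To find one, we enumerate the $n$-tuples in $\Sigma_k$ and test their basic solutions against all members of $\Sigma_k$.
\end{proof}

Polytopes in $[0,1]^n$ have rank $O(n^2 \log n)$ \cite{ES}, so for them the problem is in PSPACE.

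For hardness, let $P$ be the polytope constructed in Section~\ref{sec:exp} from an instance of \textsc{Marking} with $K$ in unary.
Then $T$ and all coefficients of $P$ are polynomially bounded.
We now write $n$ for the number of all variables of $P$, including $u$, so that $P \subseteq [-T,T]^n$.
We replace each variable by a long sum of 0/1 variables. Let $\mu := 8T+12$ and $N := T\mu$, and define
\[
  \varphi(s)_i := \sum_{j=1}^{2N} s_{ij} - N \quad (i \in [n]), \qquad
  Q := \{ s \in [0,1]^{n \times 2N} \colon \varphi(s) \in P \}.
\]
The description of $Q$ has polynomial size, and its coefficients are polynomially bounded in its dimension.

Composing cuts with $\varphi$ shows inductively that $\varphi(Q^{(k)}) \subseteq P^{(k)}$.
Since $P_I$ is a box, the polytope $\{ s \in Q \colon \varphi(s) \in P_I \}$ is obtained from the cube by imposing integer bounds on the row sums of $s$, and so it is integral.
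Hence $\rk(Q) \le \rk(P)$.

For the converse, call $s \in [0,1]^{n \times 2N}$ \emph{$k$-free} if each row has at least $k\mu$ entries equal to $\frac12$, called \emph{halves},
and at most one entry outside $\{0,\frac12,1\}$.

\begin{claim} \label{claim:lift}
If $s$ is $k$-free and $\varphi(s) \in P^{(k)}$, then $s \in Q^{(k)}$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:lift}] \isclaim
This is clear for $k=0$. Let $k \ge 1$ and let $c$ be integral.
By induction, it suffices to find a $(k-1)$-free $s'$ with $\varphi(s') \in P^{(k-1)}$ and $c^\top s' \ge \lceil c^\top s \rceil$.

Let $\bar c_i \in \Z$ be a median of the coefficients $c_{ij}$ of the halves in row $i$, and put $e_{ij} := c_{ij}-\bar c_i$.
Then $c^\top s = \bar c^\top \varphi(s) + e^\top s + N \bar c^\top \allone$.
As $\varphi(s) \in P^{(k)}$, there is an $x' \in P^{(k-1)}$ with $\bar c^\top x' \ge \lceil \bar c^\top \varphi(s) \rceil$.
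It is therefore enough to achieve $\varphi(s')=x'$ and $e^\top s' \ge \lceil e^\top s \rceil$.

First round all entries outside $\{0,\frac12,1\}$, together with two halves that have $e_{ij} \ne 0$, or all such halves if there are fewer than two.
Round up if $e_{ij}>0$ and down otherwise.
Either $e^\top s$ grows by at least one, or it becomes an integer without decreasing. Each row sum changes by at most $2$.

Each row sum now differs from its target by at most $2T+2$.
Correct it by raising halves with $e_{ij} \ge 0$ or lowering halves with $e_{ij} \le 0$, one after the other. This does not decrease $e^\top s$.
It needs at most $4T+4 = \mu/2-2$ halves, which are available by the choice of $\bar c_i$, and it creates at most one entry outside $\{0,\frac12,1\}$ in the row.
The result is $(k-1)$-free.
\end{proof}

Suppose that $x \in P^{(T-1)} \setminus P_I$. Starting from the matrix of halves and changing at most $2T$ entries per row, we obtain a $(T-1)$-free $s$ with $\varphi(s)=x$.
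Then $s \in Q^{(T-1)} \setminus Q_I$.
Thus $\rk(Q) \le T-1$ if and only if $\rk(P) \le T-1$, and Lemma~\ref{lem:marking} completes the proof.
\end{proof}


\section{Proof of Theorem 3} \label{sec:fixed}

In fixed dimension we cannot afford one variable per tape cell. Instead, the cells will correspond to tangents of a parabola.
The contents of a cell must also be erasable. We achieve this by storing them in inequalities of speed $\frac32$, which fall behind unless they are derived anew.

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Fix a deterministic one-tape machine that decides a PSPACE-complete language without leaving the cells $1,\dots,N-1$ that hold its input, where $N \ge 2$.
Such a machine exists by padding (see \cite[Section 7.4]{GJ}).
The \emph{content} of a cell is its symbol, together with the state if the head is there. Cells $0$ and $N$ always have content $\#$.
We may assume that the machine accepts if and only if cell $1$ at some time has a designated content $\acc$, and that a halted machine repeats its configuration.

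\medskip\noindent\emph{Signals and rules.}
An \emph{ordinary signal} is a triple $\theta=(\sigma,j,j')$, where $\sigma$ is a content or a pair of contents, and $j,j' \in \Z$ are \emph{positions} with $|j-j'|=1$.
It has \emph{source} $j$, \emph{target} $j'$ and \emph{type} $(\sigma,\, j \bmod 2,\, j'-j)$.
There is one further type $\star$, which consists of the signals $(\star,j,j-1)$ with $j$ odd.
The number of types is constant, and every position is incident with exactly one signal of each type.

A \emph{rule} at position $j$ has a \emph{head}, which is a signal with source $j$, and a \emph{body}, which is a set of at most two ordinary signals with target $j$.
We use the following rules; sending something to both neighbors means two rules.
\begin{itemize}
\item At odd $j$ with $0<j<2N$: if contents $\sigma$ and $\sigma'$ arrive from the left and the right, send $(\sigma,\sigma')$ to both neighbors.
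\item At even $j$ with $0<j<2N$: if $(\sigma,\sigma')$ and $(\sigma',\sigma'')$ arrive from the left and the right,
send to both neighbors the next content of a cell that holds $\sigma'$ between $\sigma$ and $\sigma''$.
\item At $j=0$ and $j=2N$: send $\#$ to both neighbors (the body is empty).
\item At $j=1$: the \emph{final rule}, with head $(\star,1,0)$ and the single body signal $\theta_\acc := (\acc,2,1)$.
\end{itemize}
Let $M_0$ consist of the signals that carry the initial content of cell $i$ from position $2i$ to its neighbors, for $0 \le i \le N$.
Let $M_{k+1}$ consist of the ordinary heads of all rules at positions $j \equiv k+1 \pmod 2$ whose body is contained in $M_k$.
Then $M_{2k}$ describes the configuration after $k$ steps.
So we can compute a number $K = 2^{O(N)}$, $K \ge N$, with the following property.
If the machine accepts, then $\theta_\acc \in M_k$ for some $k<K$. Otherwise $\theta_\acc$ lies in no $M_k$.

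\medskip\noindent\emph{The polytope.}
We use a variable $y_i$ for each type $i$, with $t := y_\star$, and one variable $w$.
The vector $v$ has entry $1$ for $t$, entry $\frac32$ for the other $y_i$, and entry $0$ for $w$.
Let $\varepsilon_i := \frac12$ if the signals of type $i$ have even sources, and $\varepsilon_i := 0$ otherwise.
For a signal $\theta$ of type $i$ between positions $l$ and $l+1$, define
\[
  f_\theta := y_i + \lceil l/2 \rceil\, w - \tfrac12 l(l+1) + \varepsilon_i .
\]
In particular, $f_{(\star,1,0)} = t$. For a rule $R$ with head $\theta$ and body $I$, define
\[
  g_R := 100 f_\theta + 1 - \sum_{\eta \in I} (4f_\eta+2).
\]
Two rules belong to the same \emph{class} if they have the same head type and the same body types. The set of classes does not depend on the input.
Within a class $r$, the functions $g_R$ differ only in the coefficient of $w$ and in the constant term.
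So the inequalities $g_R \le 0$ have a common speed $s_r$, which is $94$ for the final rule and $150-6|I|$ otherwise.
For each class $r$ we add variables $z_{r,1},\dots,z_{r,s_r-1}$, whose entries in $v$ are $-1$.
The system $Ax \le b$ is
\begin{align}
  -z_{r,i} &\le 0 && \text{for all classes $r$ and } 1 \le i < s_r, \label{eq:z} \\
  g_R + z_{r,1} + \dots + z_{r,s_r-1} &\le 0 && \text{for all classes $r$ and rules $R$ of class $r$}, \label{eq:rule} \\
  f_\theta + \tfrac12 &\le 0 && \text{for all } \theta \in M_0. \label{eq:init}
\end{align}
It has integer coefficients, and the number $n$ of its variables is a constant.
The rows \eqref{eq:z} and \eqref{eq:rule} have speed $1$, and the rows \eqref{eq:init} have speed $\frac32$.

Let $D$ be the product of the absolute values of all nonzero subdeterminants of $A$. As $n$ is constant, $D$ can be computed in polynomial time.
Let $B$ be the least multiple of $2D$ that exceeds $K$ and $\|b\|_\infty$.
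Let $C := [-\kappa T^2,\kappa T^2]^n$ for a sufficiently large constant $\kappa \in \N$.
Then $0 \in \Pi$, and all right-hand sides in the description of $\Pi$ are multiples of $D$. By Cramer's rule, $\Pi$ is integral.
Let $P$ be given by \eqref{eq:P}.

\begin{claim} \label{claim:accept}
If the machine accepts, then $\rk(P) \le T-1$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:accept}] \isclaim
We show by induction on $k<K$ that $f_\theta \le -\frac12$ holds in round $k$ for all $\theta \in M_k$. For $k=0$ this is \eqref{eq:init}.
By Lemma~\ref{lem:upper}(i), the rows \eqref{eq:z} and \eqref{eq:rule} hold in round $k$, and hence so does $g_R \le 0$ for every rule $R$.
If the body of $R$ lies in $M_k$, it follows that $f_\theta \le -\frac1{100}$ holds in round $k$ for its head $\theta$.
If $\theta \in M_{k+1}$ has type $i$, then $\frac12+\varepsilon_i+\frac32(k+1)$ is an integer, so Lemma~\ref{lem:upper}(i) gives $f_\theta \le -\frac12$ in round $k+1$.
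In the same way, once $\theta_\acc \in M_k$, the final rule gives $t \le -1$ in round $k+1$. Now apply Lemma~\ref{lem:upper}(ii).
\end{proof}

\noindent\emph{Surviving points.}
From now on, assume that the machine does not accept. We first work in the space of the variables $(y,w)$, restricting $v$ accordingly.
Let $j$ be a position and $h$ a vector of \emph{heights} indexed by the types.
Let $x(j,h)$ be the point with $w=2j$ at which $f_\theta = h_i$ whenever $\theta$ is the signal of type $i$ incident with $j$.
Shifting a signal between $l$ and $l+1$ by two positions to the right adds $w-(2l+3)$ to $f_\theta$. Summing these differences shows that
\begin{equation} \label{eq:parabola}
  f_\theta(x(j,h)) = h_i - \tfrac12 e(e+1)
\end{equation}
for every signal $\theta$ of type $i$, where $e$ is the distance from $j$ to the nearer end of $\theta$.

Put $\mu_\star := 1$ and $\mu_i := \frac12$ for ordinary types $i$.
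For $0 \le k \le T-1$, let $S_k$ consist of all points $x(j,h)$ with $|j| \le 2(T-k)$ and $h \ge -4(T-k)\allone$ that are of one of the following kinds.
\begin{itemize}
\item A \emph{regular point}: every $h_i$ is a negative integer multiple of $\mu_i$, and $\max_i |h_i| \le 4 \min_i |h_i|$. An example is $x(j,-\mu)$.
\item The \emph{witness} of an ordinary signal $\theta \notin M_{k+1}$ with source $j \equiv k+1 \pmod 2$.
Here $h_i=0$ for the type of $\theta$, $h_i=-\frac14$ for the types of the ordinary signals with target $j$ that are not in $M_k$, and $h_i=-\mu_i$ otherwise.
\item The \emph{final point}. Here $j=1$, $h_\star=0$, $h_i=-\frac14$ for the type of $\theta_\acc$, and $h_i=-\frac12$ otherwise.
\end{itemize}

\begin{claim} \label{claim:feasible}
Every point of $S_k$ satisfies $t \le 0$ and $g_R \le 0$ for all rules $R$. Every point of $S_0$ satisfies \eqref{eq:init}.
\end{claim}
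\begin{proof}[Proof of Claim~\ref{claim:feasible}] \isclaim
Consider a point $x(j,h) \in S_k$. By \eqref{eq:parabola}, $t \le h_\star \le 0$.
If $k=0$ and $\theta \in M_0$, then $f_\theta \le -\frac12$ by the choice of heights if $\theta$ is incident with $j$, and $f_\theta \le -1$ otherwise.

Let $R$ be a rule whose head $\theta$ has type $i$ and distance $e$ from $j$. Put $H := -f_\theta = |h_i| + \frac12 e(e+1)$.
Every body signal $\eta$ has distance at most $e+1$ from $j$, and $\frac12(e+1)(e+2) \le \frac32 e(e+1)+1$.
All heights are at least $-4|h_i|-1$. Hence $-f_\eta \le 4H+2$, and
\[
  g_R \le -100H+1+2(16H+6) = 13-68H.
\]
This is negative if $H \ge \frac14$. Otherwise $H=0$. Then the point is the witness of $\theta$, or it is the final point and $R$ is the final rule.
In both cases $R$ is a rule at $j$ whose body is not contained in $M_k$.
So $f_\eta \ge -\frac12$ for all body signals and $f_\eta=-\frac14$ for at least one of them, which gives $g_R \le 0$.
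\end{proof}

\begin{claim} \label{claim:protect}
Let $p=x(j,h) \in S_{k+1}$, and let $c$ be an integral vector in the space of $(y,w)$.
\begin{enumerate}
\item[\textup{(i)}] There is a point $q = x(j,h') \in S_k$ with $c^\top q^{[k]} \ge \lceil c^\top p^{[k+1]} \rceil$.
\item[\textup{(ii)}] If $c \ne 0$, there is a point $q \in S_k$ with $c^\top q^{[k]} \ge \lceil c^\top p^{[k+1]} \rceil + 1$.
\end{enumerate}
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:protect}] \isclaim
Write $c_i$ and $c_w$ for the coefficients of $y_i$ and $w$. Put $\alpha := c^\top p^{[k+1]}$, and call $c^\top q^{[k]}-\alpha = c^\top(q+v-p)$ the \emph{gain} of $q$.
A gain of $1$ always suffices for (i), and a gain of $2$ for (ii). The gain of $x(j,h')$ is $\sum_i c_i(h'_i+v_i-h_i)$.
All points chosen below have position within distance $2$ of $j$ and heights at least $\min_i h_i-4$, so they respect the bounds in the definition of $S_k$.

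Suppose that all $c_i$ are zero. Then $\alpha$ is an integer. Take $x(j,-\mu)$ for (i) and $x(j \pm 1,-\mu)$, with the sign of $c_w$, for (ii).

Suppose that some $c_i$ is negative.
Round every entry of $(h_l-v_l)_l$ to a multiple of $\mu_l$, upwards if $c_l > 0$ and downwards otherwise. Then subtract $2$ from entry $i$, and call the result $h'$.
The gain of $x(j,h')$ is at least $2$, and this point is regular.
Indeed, if $p$ is regular, no rounding occurs and every $|h_l|$ grows by an amount between $1$ and $\frac72$. Otherwise all entries of $h'$ lie in $[-4,-1]$.

Now suppose that the $c_i$ are nonnegative and not all zero.
Take $q := x(j,-\mu)$ if $p$ is a witness, and $q := p$ otherwise.
Then $h'_i+v_i-h_i \ge 1$ for all $i$, so the gain is at least $\sum_i c_i$.
This proves (i). It also proves (ii), unless one $c_i$ equals $1$ and the others vanish. In that case
\[
  \alpha \equiv h_i+\varepsilon_i+(k+1)v_i \pmod 1.
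\]
If $i=\star$, then $\alpha$ is an integer, and a gain of $1$ suffices.
Otherwise, let $\theta$ be the signal of type $i$ incident with $j$.
Then $\alpha \equiv h_i$ if the source of $\theta$ has the parity of $k$, and $\alpha \equiv h_i+\frac12$ if not. There are four cases.
\begin{itemize}
\item $h_i=0$. Then $p$ is the witness of $\theta$ in $S_{k+1}$, so the source has the parity of $k$. Again $\alpha$ is an integer.
\item $h_i \le -\frac12$. Then $\alpha \in \frac12\Z$, and $q$ has gain $\frac32$.
\item $h_i=-\frac14$, and the source has the parity of $k$. Then $p$ is the final point, $\alpha \equiv \frac34$, and $q=p$ has gain $\frac32$.
\item $h_i=-\frac14$, and the source has the parity of $k+1$. Then $\alpha \equiv \frac14$, and we need a different point $q$, of gain at least $\frac74$.
\end{itemize}
In the last case, $h_i=-\frac14$ implies $\theta \notin M_{k+1}$. Let $\omega$ be the coefficient of $w$ in $f_\theta$.
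If $c_w=\omega$, let $q$ be the witness of $\theta$ in $S_k$. Its gain is $\frac32+f_\theta(q)-f_\theta(p)=\frac74$.
If $c_w \ne \omega$, let $q := x(j \pm 2,-\mu)$ and let $\theta'$ be $\theta$ shifted by $\pm 2$, with the sign of $c_w-\omega$.
Up to a constant, $c^\top x - f_{\theta'}(x)$ equals $(c_w-\omega \mp 1)w$, which does not decrease from $p$ to $q$.
Since $f_{\theta'}(q)=-\frac12$ and $f_{\theta'}(p) \le -\frac54$ by \eqref{eq:parabola}, the gain is at least $\frac94$.
\end{proof}

Let $\hat S_k$ be the set of all $(p,z)$ with $p \in S_k$ that satisfy \eqref{eq:z} and \eqref{eq:rule}. By Claim~\ref{claim:feasible}, it contains $S_k \times \{0\}$.

\begin{claim} \label{claim:all}
$\hat S_k \subseteq X_k$ for $0 \le k \le T-1$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:all}] \isclaim
As $N \le T$, the points of $\hat S_0$ have entries of size $O(T^2)$. So the case $k=0$ follows from Claim~\ref{claim:feasible} if $\kappa$ is large enough.
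Let $\hat p=(p,z) \in \hat S_{k+1}$ with $p=x(j,h)$, and let $\hat c=(c,\gamma)$ be a nonzero integral vector.
We verify condition (b) of Lemma~\ref{lem:lower}. If $\gamma=0$, take $(q,0)$ with $q$ from Claim~\ref{claim:protect}(ii).

Let $\gamma \ne 0$. In each class $r$, select a rule $R$ that maximizes $g_R$ at $p$. It also maximizes $g_R$ at every other point with $w=2j$.
Write $a_{r,0}^\top x \le b_{r,0}$ for its row \eqref{eq:rule}, and $a_{r,i}^\top x \le b_{r,i}$ for the rows \eqref{eq:z}.
Put $\gamma_{r,0} := 0$ and $\lambda_{r,i} := \max_{l \ge 0} \gamma_{r,l} - \gamma_{r,i}$ for $0 \le i < s_r$.
These are nonnegative integers, not all zero, and each class has an index $i$ with $\lambda_{r,i}=0$. Moreover,
\[
  \hat c = (c',0) + \sum_{r,i} \lambda_{r,i}\, a_{r,i}
\]
for some integral $c'$. Let $q$ be the point given by Claim~\ref{claim:protect}(i) for $c'$.
We extend $q$ to $\hat q \in \hat S_k$ by assigning, in each class, the whole slack $-g_R(q) \ge 0$ to one of the rows with $\lambda_{r,i}=0$.
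Then all rows with $\lambda_{r,i}>0$ are tight at $\hat q$.
These rows have speed $1$. With the integer $\Lambda := \sum_{r,i} \lambda_{r,i}(b_{r,i}+T-k-1)$, we therefore get
\[
  \hat c^\top \hat p^{[k+1]} \le c'^\top p^{[k+1]} + \Lambda
  \qquad\text{and}\qquad
  \hat c^\top \hat q^{[k]} = c'^\top q^{[k]} + \Lambda + \sum_{r,i} \lambda_{r,i} \ge \lceil c'^\top p^{[k+1]} \rceil + \Lambda + 1.
\]
Since $\hat q \in X_k$ by induction, this is condition (b).
\end{proof}

The final point, extended by $z=0$, lies in $X_{T-1}$ and has $t=0$. So $\rk(P)=T$ by Lemma~\ref{lem:lower}.
Together with Claim~\ref{claim:accept}, this shows that $\rk(P) \le T-1$ if and only if the machine accepts.
This proves the theorem in dimension $n_0 := n+1$. Adding variables that are fixed to zero does not change the rank.
\end{proof}


\section{Further hardness results} \label{sec:further}

By the time hierarchy theorem, Theorem~\ref{thm:exp} yields a lower bound that needs no complexity assumption.

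\begin{corollary}
There is an $\varepsilon>0$ such that no deterministic algorithm computes the Chv\'atal rank of all rational polytopes of encoding length $L$ in time $O(2^{L^\varepsilon})$.
\end{corollary}

In the proof of Theorem~\ref{thm:cube}, the number of rounds is polynomial, and Claim~\ref{claim:space} does not require $P$ to lie in the cube.
This determines the complexity for arbitrary polytopes when $k$ is small.

\begin{corollary} \label{cor:unary}
\Rank{} is PSPACE-complete if $k$ is given in unary. With $k$ in binary, it belongs to EXPSPACE.
\end{corollary}

As in \cite{BS}, a single known inequality decides the outcome of each reduction.
It is $t \le 0$ in Sections~\ref{sec:exp} and~\ref{sec:fixed}, and its composition with $\varphi$ in Section~\ref{sec:cube}.
So our results also apply to the rank of an inequality, and to linear optimization over $P^{(k)}$.

\begin{corollary}
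Given a rational polytope $P \subseteq \R^n$, $k \in \N$, $c \in \{0,1\}^n$ and $\delta \in \Z$ such that $c^\top x \le \delta$ is valid for $P_I$,
deciding whether it is valid for $P^{(k)}$ is EXPTIME-hard.
The problem is PSPACE-complete for $P \subseteq [0,1]^n$, and PSPACE-hard in every fixed dimension $n \ge n_0$.
\end{corollary}

Averkov et al.\ \cite{ACDDF} study the number of rounds after which $P^{(k)}$ lies in the affine hull of $P_I$.
In Section~\ref{sec:exp}, this affine hull is the hyperplane $t=0$, which gives one more consequence.

\begin{corollary}
Given a rational polytope $P$ and $k \in \N$, deciding whether $\dim P^{(k)} = \dim P_I$ is EXPTIME-hard.
\end{corollary}


\section{Concluding remarks}

Our upper and lower bounds match in the 0/1 cube and for unary $k$.
They do not match for arbitrary polytopes with $k$ in binary, where we only place the problem between EXPTIME and EXPSPACE.
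It would be EXPTIME-complete if all closures $P^{(k)}$ could be described by inequalities whose encoding length is polynomial in that of $P$, uniformly in $k$.
We do not know whether this is true, and we have no matching upper bound in fixed dimension either.

The constant $n_0$ in Theorem~\ref{thm:fixed} is large, and our proof says nothing about the plane or three-dimensional space.
Finally, our reductions distinguish rank $T$ from rank at most $T-1$. They leave open how hard it is to approximate a large Chv\'atal rank within a constant factor.


\end{document}
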